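\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\eps}{\epsilon}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\md}[1]{\,(\operatorname{mod} #1)}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{kor}[thm]{Corollary}

\title{A three squares theorem for norm forms and smooth numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be any number field. We show that a locally represented squarefree integer $n$ is the sum of a square and a positive norm from $F$, and that the norm can be taken free of prime factors larger than $n^\eps$. This holds unconditionally with $N^{o(1)}$ exceptions up to $N$, and for all large squarefree $n$ under a weak form of the generalized Riemann hypothesis. For $F=\Q$ it represents $n$ as a square plus a smooth number. The main tool is a bound, uniform in $n$, for bilinear sums over the factorizations of $n-x^2$.
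\end{abstract}

\maketitle

\section{Introduction}

\subsection{Ternary forms and norm forms}
Given a number field $F$ with norm $N_F$, one would like to know for which positive integers $n$ the equation
\begin{align}\label{eq:main}
n=x^2+N_F(y),\qquad x\in\Z,\quad y\in\mc O_F,\quad N_F(y)>0,
\end{align}
is soluble. It is necessary that $n$ be \emph{locally represented}, that is, that $n=x^2+N_F(y)$ have a solution in $\Z_\ell\times(\mc O_F\otimes\Z_\ell)$ for each prime $\ell$.

If $F$ is imaginary quadratic, the right hand side is a positive ternary quadratic form. For $F=\Q(i)$ the local conditions suffice by the three squares theorem, and in general they suffice for large squarefree $n$ by a theorem of Duke \cite{Du}. Blomer \cite{Bl} and Waibel \cite{Wa} proved versions that are uniform in the form, and these allow multiplicative restrictions on the variables. For example, Waibel represents every large admissible $n$ by three squares of $n^{57/116+\eps}$-smooth numbers, improving on \cite{BBD}. All of this rests on theta series.

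For fields of higher degree no theta series is available. Much is known about rational solutions, see Browning and Heath-Brown \cite{BHB} and Browning and Schindler \cite{BS}, but \eqref{eq:main} is a binary additive problem with only $\sqrt n$ candidates for $x$. If $F$ is Galois of degree at least three, a sieve would have to remove more than half of the primes up to $\sqrt n$ from a sequence of length $\sqrt n$. The circle method can treat almost all $n\le N$, but even under the generalized Riemann hypothesis it leaves about $N^{1/2}$ exceptions in problems of this type, cf.\ \cite{Mi}. We prove the following.

\begin{thm}\label{thm:main}
For every number field $F$ there is a set $\mc E_F$ of positive integers with
\begin{align}\label{eq:exc}
\#\{n\in\mc E_F\mid n\le N\}\ll\exp\big((\log N)^{0.999}\big)
\end{align}
and the following property. Let $\eps>0$. Every sufficiently large, squarefree, locally represented $n\notin\mc E_F$ has a representation \eqref{eq:main} in which no prime factor of $N_F(y)$ exceeds $n^\eps$. The number of possible $x$ is $\gg\sqrt n(\log n)^{-C}$ for some $C=C(\eps)$.

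The set $\mc E_F$ is finite if there is a $\delta>0$ such that no $L$-function of a unitary Hecke character of a number field vanishes in $\Re s>1-\delta$.
\end{thm}

For characters of finite order such a half-plane is now known. It is due to OpenAI \cite{OA1} over $\Q$ and $\Q(\sqrt{-3})$, and to Cureton and Thorner \cite{CT} in general, see also Liu \cite{Liu}. We use this result. The set $\mc E_F$ comes only from characters of infinite order, and we are not able to prove unconditionally that it is finite.

\subsection{Bounds for bilinear sums}
To state the estimate behind Theorem \ref{thm:main}, we fix a Galois number field $E$ and an integer $r\ge4$. Let $n$ be large and squarefree, and put $K=\Q(\sqrt n)$. Write $|\mf a|$ for the norm of an ideal of $K$, and $K_{\mf k}$ for the group of totally positive $\eta\equiv1\,(\operatorname{mod}^\times\mf k)$. By a \emph{character modulo $\mf k$} we mean a unitary character $\psi$ of the group of fractional ideals coprime to $\mf k$ such that
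\[
\psi((\eta))=(\eta/\bar\eta)^{i\tau_\psi}\qquad(\eta\in K_{\mf k})
\]
for some $\tau_\psi\in\R$. We extend $\psi$ by zero. It has finite order exactly if $\tau_\psi=0$. We call $n$ \emph{regular} if
\[
L(s,\psi\circ N_{EK/K})\neq0\quad\text{for}\quad\Re s\ge1-(\log n)^{-1/200},\ |\Im s|\le n,
\]
whenever $|\mf k|\le n$ and $0<|\tau_\psi|\le n$.

Put $X=\sqrt n$, $\LL=\log n$ and
\[
P=\exp((\log\LL)^2),\quad Q=P^r,\quad z=\exp(\LL^{1/200}),\quad H=\exp(\LL^{1/100}),\quad M=\frac X{Qz}.
\]
Each of $P,z,H$ exceeds every fixed power of the preceding member of the list $\LL,P,z,H$. We write $y\sim Y$ for $Y<y\le(1+\frac1{100r})Y$.

Let $\mc S$ be the set of odd primes that split completely in $EK$. Let $R_0$ be twice the conductor of the maximal abelian subfield of $E$, and let $\mc H\subseteq(\Z/R_0\Z)^\times$ be the subgroup belonging to this subfield. We denote by $\mc U$ the set of $m\sim M$ that lie in $\mc H$ and have no prime factor $\le z$. For odd $m$, let $\rho(m)$ be the number of square roots of $n$ modulo $m$. Finally, fix a smooth $w:\R\to[0,1]$ that is supported in $[\frac14,\frac34]$ and equals $1$ on $[\frac13,\frac23]$. We consider
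\[
S(\alpha,\beta)=\sum_xw\Big(\frac xX\Big)\sum_{qgm\cdot pl=n-x^2}\alpha(m)\beta(l).
\]
Here $p\sim H$ and $g\sim z/2$ run over $\mc S$, and $q$ runs over the products of $r$ distinct primes $\ell\sim P$ from $\mc S$.

\begin{thm}\label{thm:bilinear}
Let $n$ be regular, and let $\alpha,\beta$ take values in $[-1,1]$. Suppose that $\alpha$ is supported on $\mc U$ and that
\begin{align}\label{eq:meanzero}
\Big|\sum_{m\le y}\alpha(m)\rho(m)\Big|\le Mz^{-1/2}\quad\text{for all }y.
\end{align}
Then $S(\alpha,\beta)\ll X\LL^{2-r/800}$.
\end{thm}

Both $m$ and $l$ have size $n^{1/2-o(1)}$, and their coefficients are arbitrary apart from the support of $\alpha$ and \eqref{eq:meanzero}. By taking $r$ large, we save any power of $\log n$.

For the proof we multiply $x+\sqrt n$ by a prime $p$. This produces the numbers $y+p\sqrt n$ with $p\mid y$. If the divisibility condition can be replaced by its probability, the average over $p$ makes the sum accessible to Hecke characters. For rational integers this strategy is due to Tao \cite{Tao}, and Helfgott and Radziwi{\l}{\l} \cite{HR} and Pilatte \cite{Pi} carried it out with traces of high powers. The idea of gaining arbitrary powers of the logarithm from vertices with unusually many small prime factors comes from the dilation graphs of \cite{OA2}, see also Walsh \cite{Wal}.

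Our graph lives on the ideals of a field whose discriminant is as large as the problem permits, and we do not count its closed walks. Instead, we split the primes $p$ into two classes. The operator to be estimated then becomes a sum of independent matrices of small norm, and Bernstein's inequality for matrices applies.

\subsection{Applications}
For a fixed quadratic polynomial, results such as Harman's \cite{Ha} give a positive proportion of $x^{4/5+\eps}$-smooth values of $x^2+1$. On the additive side, Blomer, Grimmelt, Li and Rydin Myerson \cite{BGLR} write every large integer as a smooth number plus two squares of almost primes. Theorem \ref{thm:main} for $F=\Q$ shows that one square is enough, and for $F=\Q(i)$ it refines the three squares theorem.

\begin{kor}\label{cor:smooth}
Let $\eps>0$. With at most $O(\exp((\log N)^{0.999}))$ exceptions, every squarefree $n\le N$ is the sum of a square and a positive $n^\eps$-smooth integer. If $n\not\equiv7\md8$, the smooth integer can be taken to be a sum of two squares.
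\end{kor}

In $n=x_1^2+x_2^2+x_3^2$ this restricts $x_2^2+x_3^2$. It says nothing about the prime factors of the individual variables. In the opposite direction, we can prescribe the exact number of prime factors, and in particular its parity.

\begin{kor}\label{cor:primes}
Fix $j\ge6000$. With at most $O(\exp((\log N)^{0.999}))$ exceptions, every squarefree $n\le N$ can be written as $n=x^2+p_1\cdots p_j$ with primes $p_i$ such that $p_3\cdots p_j\le\exp(2(\log n)^{1/100})$.
\end{kor}

Under the hypothesis at the end of Theorem \ref{thm:main}, both corollaries have only finitely many exceptions.

\textit{Notation and conventions.} Implied constants may depend on $F,E,r,\eps$. Throughout, $n$ is squarefree and large in terms of these, so that $\sqrt n$ lies in none of the fixed fields that occur. We write $D$ for the discriminant of $K$ and put $\kappa=2\sqrt{n/D}\in\{1,2\}$. The \emph{content} of an integral ideal $\mf a$ is the largest rational integer $h$ dividing it. Then $\mf a\cap\Z=(|\mf a|/h)\Z$, and $\mf a$ is \emph{primitive} if $h=1$. There are $O(Y\log Y)$ ideals of norm at most $Y$. Functions of integral ideals are zero on other fractional ideals. We fix a smooth $V:\R\to[0,1]$ that is supported in $[\frac14,4]$ and equals $1$ on $[\frac12,2]$, and we put $T=\exp(\LL^{1/2})$.

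\section{Hecke characters and quadratic roots}

We first show that irregular integers are rare.

\begin{lemma}\label{lemma:regular}
The number of irregular squarefree $n\le N$ is $\ll\exp((\log N)^{0.999})$.
\end{lemma}

\begin{proof}
Let $\pi$ run over the cuspidal representations of $\operatorname{GL}_2$ over $E$ with central character of finite order and analytic conductor at most $U$. By \cite[Theorem 1.2]{TZ}, the functions $L(s,\pi)$ have in total $\ll U^{c(1-\sigma)}$ zeros with $\Re s\ge\sigma$ and $|\Im s|\le U$, where $c=c(E)$.

Let $N/2<n\le N$ be irregular because of $\psi$. Since $\tau_\psi\ne0$, the character $\psi\circ N_{EK/K}$ is not invariant under $\operatorname{Gal}(EK/E)$. Its automorphic induction $\pi$ to $E$ is therefore cuspidal. It has the same $L$-function, central character of finite order and analytic conductor $N^{O(1)}$. Moreover, $\pi$ is invariant under the twist by the quadratic character of $EK/E$. A cuspidal $\pi$ has at most three nontrivial self-twists, so it arises from $O(1)$ values of $n$. Hence there are $\exp(O((\log N)^{0.995}))$ such $n$, and we sum over dyadic ranges.
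\end{proof}

By \cite[Theorem 1.1 and Corollary 1.2]{CT}, or by the main theorem of \cite{Liu}, every Hecke character $\chi$ of finite order of any number field satisfies
\begin{align}\label{eq:qrh}
L(s,\chi)\ne0\qquad(\Re s>31/32).
\end{align}
In particular $L(1,\chi_D)\gg\LL^{-1}$, where $\chi_D$ is the character of $K$.

We call a character $\psi$ modulo $\mf k$ \emph{degenerate} if $\psi\circ N_{EK/K}$ is trivial. By class field theory such a $\psi$ comes from a character of $\operatorname{Gal}(EK/K)\cong\operatorname{Gal}(E/\Q)$. Thus there are $O(1)$ degenerate characters modulo $\mf k$. They have $\tau_\psi=0$, and
\begin{align}\label{eq:degenerate}
\psi(\mf m)=1\quad\text{if }(\mf m,\mf k)=1\text{ and }|\mf m|\in\mc H.
\end{align}

\begin{lemma}\label{lemma:primes}
\textup{(a)} Fix an abelian extension $F_1/F_0$ of number fields, an element $\sigma$ of its Galois group and $\vartheta>0$. For $P\le Y\le X$, there are $\gg Y/\log Y$ primes in $(Y,(1+\vartheta)Y]$ that split in $K$ and are norms of prime ideals of $F_0$ with Frobenius $\sigma$. In particular, this interval contains $\gg Y/\log Y$ elements of $\mc S$.

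\textup{(b)} Let $n$ be regular, let $\psi$ be a nondegenerate character modulo $\mf k$, and let $|\mf k|,|\tau_\psi|,|t|\le z$. Then
\[
\sum_{p\in\mc S,\ p\sim H}\ \sum_{|\mf p|=p}\psi(\mf p)p^{it}\ll Hz^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let $\Psi$ be a unitary Hecke character of a field of bounded degree, with analytic conductor $n^{O(1)}$. Suppose that $2\le Y\le n$ and $\sigma_0\ge\frac12$, and that $L(s,\Psi)\ne0$ for $\Re s>\sigma_0$, $|\Im s|\le Y$. By the explicit formula \cite[Chapter 5]{IK}, the sum of $\Psi(\mf P)\log N\mf P$ over $N\mf P\le Y$ equals the contribution of a possible pole plus $O(Y^{\sigma_0}\LL^2)$.

For (a) we apply this to the characters of $\operatorname{Gal}(F_1K/F_0)$ and use \eqref{eq:qrh}. For (b) we take $\Psi=(\psi\circ N_{EK/K})N^{it}$, whose $L$-function is entire. We may take $\sigma_0=1-\LL^{-1/200}$, by \eqref{eq:qrh} if $\tau_\psi=0$ and by regularity otherwise. Then $H^{\sigma_0}=H/z$. The unramified primes of degree one in $EK$ of norm $\sim H$ are those above $\mc S$, and $[E:\Q]$ of them lie above each $\mf p$. Partial summation gives the claim.
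\end{proof}

Let $W_h(D;c)=\sum_{b^2\equiv D\md c}e(hb/c)$. Duke, Friedlander and Iwaniec \cite[Theorem 1.1]{DFI} proved that
\begin{align}\label{eq:dfi}
\sum_{c\equiv0\md R}\varphi(c)W_h(D;c)\ll h^{1/4}(Y+h\sqrt D)^{3/4}D^{1/8-1/1332}
\end{align}
for all positive fundamental discriminants $D$, all $h,R,Y\ge1$, and all smooth $\varphi$ supported in $[Y,2Y]$ with $|\varphi(y)|\le1$ and $y^2|\varphi''(y)|\le1$. For $Y\le XT^{O(1)}$ the right hand side is $\ll hT^{O(1)}X^{1-1/666}$. The same bound holds for $W_h(n;c)$, because $W_{2h}(4n;4c)=2W_h(n;c)$.

Let $f=[a,b,c]$ be an integral binary quadratic form of discriminant $D$ with $a>0$, and let $f(v,v')$ be the symmetric bilinear form with $f(v,v)=f(v)$. We identify $\Z^2$ with the fractional ideal
\[
\mf b_f=\Z+\Z\,\frac{b+\sqrt D}{2a},
\]
which has norm $1/a$. For $0\ne v\in\Z^2$, the ideal $\langle v\rangle=v\mf b_f^{-1}$ is integral of norm $|f(v)|$. Its content is the content of $v$, that is, the greatest common divisor of the coordinates of $v$. The ideal $\overline{\langle v\rangle}\langle v'\rangle$ is generated by
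\begin{align}\label{eq:product}
a\bar vv'=f(v,v')+\kappa^{-1}\det(v,v')\sqrt n.
\end{align}
Every primitive ideal of norm $a$ equals $\mf b_f^{-1}$ for exactly one $f$ with $0\le b<2a$. For such an $f$ with $a\gg X$, the coordinates of $v$ satisfy
\begin{align}\label{eq:coordinates}
\|v\|\ll(|v|+|\bar v|)\,a/X,
\end{align}
where $|v|,|\bar v|$ refer to the two real embeddings.

An \emph{orientation} is a choice of one prime ideal $\mf l$ above each $\ell\in\mc S$. We make these choices independently and uniformly at random, and we write $\E$ for the expectation. The vectors $v$ with $\mf l\mid\langle v\rangle$ reduce to a line $\xi_\ell(f)\in\mathbb P^1(\mathbb F_\ell)$. We show that these lines are equidistributed. Call a smooth function $\Phi(y_1,y_2)$ \emph{tame} if it is supported in $T^{-O(1)}\le y_1\le T^{O(1)}$, $|y_2|\le T^{O(1)}$, and its derivatives of order at most $10$ are bounded by $T^{O(1)}$.

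\begin{lemma}\label{lemma:equi}
Let $R\le T$ be a product of distinct primes from $\mc S$, let $\xi_\ell\in\mathbb P^1(\mathbb F_\ell)$ for $\ell\mid R$, and let $\Phi$ be tame. Then
\[
\E\!\!\sum_{\substack{f=[a,b,c]\\ \xi_\ell(f)=\xi_\ell\ (\ell\mid R)}}\!\!\Phi\Big(\frac aX,\frac bX\Big)=\frac{L(1,\chi_D)X}{2\zeta(2)}\prod_{\ell\mid R}\frac1{\ell+1}\iint\Phi\,\frac{dy_1dy_2}{y_1}+O(X^{0.999}).
\]
\end{lemma}

\begin{proof}
Choose a primitive vector $v=(v_1,v_2)$ lying on all the lines $\xi_\ell$, with $1\le v_2\le R$ and with $v_1$ of the size of a large fixed power of $T$. Then $f(v)\asymp av_1^2$ on the support of $\Phi$. Since $\langle v\rangle$ is primitive, the event $\xi_\ell(f)=\xi_\ell$ has probability $\frac12$ if $\ell\mid f(v)$ and probability $0$ otherwise. Complete $v$ to a matrix in $\operatorname{SL}_2(\Z)$ with entries $T^{O(1)}$, and transform $f$ by it. This preserves the measure $da\,db/a$. Hence the left hand side equals $\prod_{\ell\mid R}\frac12$ times
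\[
\sum_{R\mid a}\ \sum_{b^2\equiv D\md{4a}}\Phi_1\Big(\frac aX,\frac bX\Big)=\sum_h\sum_{R\mid a}\frac X{4a}W_h(D;4a)\int\Phi_1\Big(\frac aX,y\Big)e\Big(-\frac{hyX}{4a}\Big)dy,
\]
where $\Phi_1$ is tame and has the same integral as $\Phi$, and where we used Poisson summation.

For $h\ne0$ we integrate by parts six times and apply \eqref{eq:dfi} on dyadic ranges. These terms contribute $O(X^{0.999})$. For $h=0$ we put $\rho(a)=\frac12W_0(D;4a)$, which agrees with the earlier definition for odd $a$. Then
\[
\sum_{R\mid a}\frac{\rho(a)}{a^s}=\frac{\zeta(s)L(s,\chi_D)}{\zeta(2s)}\prod_{\ell\mid R}\frac2{\ell^s+1}.
\]
After Mellin inversion we move the contour to $\Re s=\frac34$. The pole gives the main term. By Burgess' bound, the remaining integral is $\ll X^{15/16+\eps}$.
\end{proof}

The second consequence of \eqref{eq:dfi} concerns moduli with a short prime factor. The argument follows \cite{DFI95}.

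\begin{lemma}\label{lemma:roots}
Let $2\le G\le T$ and $X/T\le GY\ll X$. Let $g\sim G$ run over $\mc S$, and let $|\beta|\le1$ be supported on odd $l\sim Y$. Let $R$ be coprime to all $gl$ with $\beta(l)\neq0$. Then, for all $x_0\in\Z$ and $t\in\R$,
\begin{multline*}
\sum_{g,l}\beta(l)\sum_{\substack{x\equiv x_0\md R\\ gl\mid n-x^2}}w\Big(\frac xX\Big)\Big(\frac{n-x^2}{gl}\Big)^{it}\\
=\sum_{g,l}\beta(l)\frac{\rho(gl)}{Rgl}\int w\Big(\frac xX\Big)\Big(\frac{n-x^2}{gl}\Big)^{it}dx+O\Big(\frac{X\LL R^4(1+|t|)^4}{G^{1/2}}\Big).
\end{multline*}
\end{lemma}

\begin{proof}
The number of square roots of $n$ modulo $c$ is bounded by a constant times the number of divisors of $c$. Both sums are therefore $O(X\LL)$, and we may assume $R(1+|t|)\le G$. The terms with $g\mid l$ contribute $O(X\LL/G)$, and we discard them.

Put $w_t(y)=w(y)(1-y^2)^{it}$. For $g\nmid l$ and a class $\nu\md{Rl}$ with $\nu^2\equiv n\md l$, define
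\[
\mc R_g(l,\nu)=\sum_{h\ne0}\frac X{Rgl}\,\hat w_t\Big(\frac{hX}{Rgl}\Big)\sum_{\substack{\mu\md{Rgl},\ \mu\equiv\nu\md{Rl}\\ \mu^2\equiv n\md g}}e\Big(\frac{h\mu}{Rgl}\Big).
\]
The coefficient of the inner sum is $\ll\Xi|h|^{-3}$ with $\Xi=R^2(1+|t|)^3$, and its first two derivatives with respect to $\log l$ are $\ll T^{O(1)}|h|^{-3}$. By Poisson summation and the Cauchy--Schwarz inequality, the square of the error is
\[
\ll Y\LL\sum_lV\Big(\frac lY\Big)\sum_\nu\Big|\sum_{g\nmid l}g^{-it}\mc R_g(l,\nu)\Big|^2,
\]
where we dropped the condition $\nu\equiv x_0\md R$.

We open the square. For $g\ne g'$ and frequencies $h,h'$, the sums over $\nu,\mu,\mu'$ combine to $RW_j(n;gg'l)$ if $hg'-h'g=Rj$ with $j\in\Z$, and to zero otherwise. If $j=0$, then $g\mid h$ and $g'\mid h'$. Hence the terms with $g=g'$ or $j=0$ contribute $O(R\Xi^2GY\LL)$ to the sum over $l$. Removing the condition $(l,gg')=1$ from the other terms costs the same amount. By \eqref{eq:dfi}, what remains is $\ll T^{O(1)}X^{1-1/666}$. Thus the square of the error is $\ll R\Xi^2GY^2\LL^2$, which suffices.
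\end{proof}

\section{A graph attached to the bilinear sum}

In this and the next two sections we work under the assumptions of Theorem \ref{thm:bilinear}. Put $\gamma(\mf m)=\alpha(m)$ if $|\mf m|=gm$ with $g\in\mc S$, $g\sim z/2$ and $m\in\mc U$, and put $\gamma(\mf m)=0$ otherwise.

We choose a random orientation. Independently, we split the primes $p\in\mc S$ with $p\sim H$ uniformly at random into two sets $\mc P_1,\mc P_2$. The symbol $\E$ refers to both choices, and $\mf p$ is always the chosen ideal above $p$. The chosen ideals above the primes $\ell\in\mc S$ with $\ell\sim P$ are called \emph{marks}. By Lemma \ref{lemma:primes} their number lies between $P/\LL$ and $P$. Let $\mc D_j$ be the set of products of $j$ distinct marks. We define
\[
u(\mf c)=\sum_xw\Big(\frac xX\Big)\sum_{\mf q\in\mc D_r}\ \sum_{\bar{\mf q}\bar{\mf m}\mf c=(x+\sqrt n)}\gamma(\mf m),\qquad u_i(\mf N)=\sum_{p\in\mc P_i}u(\mf N/\mf p)\quad(i=1,2).
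\]

An ideal $\mf c$ that occurs here has norm $\asymp X$ and content at most $2$. It therefore leaves $O(1)$ choices for $x$, and $\mf q\mf m$ determines $\mf q$. Hence the sums $u(\mf c)$ have $O(X\LL)$ nonzero terms in total, and
\begin{align}\label{eq:sup}
u(\mf c)\ll1,\qquad u_i(\mf N)\ll\LL.
\end{align}

Every odd divisor of $n-x^2$ is the norm of exactly one ideal divisor of $x+\sqrt n$. Consequently,
\[
S(\alpha,\beta)=2^{r+1}\,\E\sum_{\mf l}\beta(|\mf l|)\sum_{p\in\mc P_1\cup\mc P_2}u(\mf p\mf l),
\]
where $\mf l$ now runs over all integral ideals. We apply the Cauchy--Schwarz inequality in $\mf l$. The diagonal terms are $O(X\LL)$. A pair $p\ne p'$ lies in $\mc P_1\times\mc P_2$ with probability $\frac14$, and we substitute $\mf N=\mf p\mf p'\mf l$. This gives
\begin{align}\label{eq:cs}
S(\alpha,\beta)^2\ll\frac{X\LL}H\big(X\LL+\E\,|\langle u_1,u_2\rangle|\big).
\end{align}

Next, we multiply by many further marks. Put
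\[
J=\lfloor\LL^{1/100}\rfloor,\qquad\Delta=\binom Jr\asymp\LL^{r/100},\qquad Z=|\mc D_{J-r}|\,HX,
\]
and note that
\begin{align}\label{eq:marks}
|\mc D_J|\,\Delta\le|\mc D_{J-r}|\,Q.
\end{align}

A \emph{centre} is a triple $(p,\mf M,\mf D)$ with $p\in\mc P_1\cup\mc P_2$ and $\mf D\in\mc D_J$, such that $\mf M\mf D$ is primitive and every mark dividing $\mf M$ divides $\mf D$. Thus $\mf M\mf D$ determines $\mf D$. The centre is \emph{active} if $\mf p\mid\mf M$. A \emph{leaf} is a pair $(\mf N,\mf E)$ with $\mf E\in\mc D_{J-r}$ such that the content of $\mf N\mf E$ is a power of $2$. Here $\mf M,\mf N$ are integral ideals. We join a centre to a leaf with the weight
\begin{align}\label{eq:edge}
V\Big(\frac{|\mf M|Q}{HX}\Big)w\Big(\frac y{pX}\Big)\quad\text{if }\mf D=\mf q\mf E\text{ and }\bar{\mf q}\overline{\mf M}\mf N=(y+p\sqrt n)
\end{align}
for some $\mf q\in\mc D_r$ and some positive integer $y<pX$. Such a $y$ is unique. Edges of weight zero are ignored, so only finitely many vertices have neighbours.

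Let $B_p$ be the matrix of these weights, with rows indexed by the centres with first entry $p$ and columns indexed by the leaves. Let $\Pi_p$ be the diagonal projection onto the active centres. Let $C_i$ be the matrix obtained by stacking the active rows of all $B_p$ with $p\in\mc P_i$. On active centres we put $\phi(p,\mf M,\mf D)=\gamma(\mf M/\mf p)$, and we use the same letter for its restrictions. By \eqref{eq:marks},
\begin{align}\label{eq:phi}
|\phi|\le1,\qquad\|\phi\|^2\ll H\cdot\frac{X\LL}Q\cdot|\mc D_J|\ll\frac{Z\LL}\Delta.
\end{align}
Finally, let $\tilde u_i=C_i^T\phi$. We extend it by zero to all pairs $(\mf N,\mf E)$ with $\mf E\in\mc D_{J-r}$.

\begin{lemma}\label{lemma:lift}
We have $\sum_{\mf N,\mf E}|\tilde u_i(\mf N,\mf E)-u_i(\mf N)|^2\ll ZP^{-1/2}$.
\end{lemma}

\begin{proof}
Suppose that the centre in \eqref{eq:edge} is active, say $\mf M=\mf p\mf m$. Then $p\mid y$, say $y=px$, and $\bar{\mf q}\bar{\mf m}\mf N=\mf p(x+\sqrt n)$. Since $\mf M$ is primitive, we have $\mf p\nmid\bar{\mf m}$, and so $\mf p\mid\mf N$. The factor $V$ equals $1$ on the support of $\phi$. Hence $\tilde u_i(\mf N,\mf E)$ is a subsum of the sum over $(p,x,\mf q,\mf m)$ that defines $u_i(\mf N)$.

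A term can be missing only if the product of $p$ and $|\mf E|$ is not coprime to $n-x^2$. For given $x$, this happens for $\ll H|\mc D_{J-r}|\LL^3/P$ pairs $(p,\mf E)$. In total $O(Z\LL^4/P)$ terms are missing, and $O(\LL)$ of them belong to any one pair $(\mf N,\mf E)$.
\end{proof}

We have $\sum_{\mf N,\mf E}u_i(\mf N)^2\ll Z\LL^2$, so Lemma \ref{lemma:lift} gives
\begin{align}\label{eq:lifted}
\langle u_1,u_2\rangle=\frac{HX}Z\langle\tilde u_1,\tilde u_2\rangle+O(HX\LL P^{-1/4}).
\end{align}
By \eqref{eq:phi}, we also have
\begin{align}\label{eq:split}
\langle\tilde u_1,\tilde u_2\rangle^2=\langle C_2\tilde u_1,\phi\rangle^2\ll\frac{Z\LL}\Delta\|C_2\tilde u_1\|^2=\frac{Z\LL}\Delta\big(\Sigma+\langle A\phi,\phi\rangle\big),
\end{align}
where
\begin{align}\label{eq:A}
\Sigma=\sum_{p\in\mc P_2}\frac{\|B_p\tilde u_1\|^2}{p+1},\qquad A=\sum_{p\in\mc P_2}C_1B_p^T\Big(\Pi_p-\frac1{p+1}\Big)B_pC_1^T.
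\end{align}
In $\Sigma$, the condition $\mf p\mid\mf M$ has been replaced by its probability. The symmetric matrix $A$ measures the error made in doing so.

\section{A uniform bound for the operator norm}

In this section the sets $\mc P_1,\mc P_2$ are fixed. Put $k=2\lceil\LL^{1/50}\rceil$, so that $H^2(2P)^J\le e^k$. Let $\mc V$ be the set of nonzero $v\in\Z^2$ with $\|v\|\le e^{c_0k}$, where $c_0$ is a sufficiently large constant.

We first describe a model for a finite piece of the graph. Let $f$ be a \emph{real} binary form of discriminant $D$. Let $\xi$ consist of an arbitrary line $\xi_\ell\in\mathbb P^1(\mathbb F_\ell)$ for each $\ell\in\mc S$ with $\ell\sim P$ or $\ell\sim H$. Write $\Gamma_\ell\subset\Z^2$ for the preimage of $\xi_\ell$. The vertices of the model are as follows.
\begin{itemize}
\item A centre is a triple $(p,v,d)$. Here $v\in\mc V$ is primitive and lies in $\Gamma_\ell$ for exactly $J$ of the primes $\ell\sim P$, and $d$ is the product of these primes. The centre is active if $v\in\Gamma_p$.
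\item A leaf is a pair $(v',d')$. Here the content of $v'\in\mc V$ is a power of $2$, and $d'$ is a product of $J-r$ distinct primes $\ell\sim P$ with $v'\in\Gamma_\ell$.
\end{itemize}
We join them with the weight
\begin{align}\label{eq:modeledge}
V\Big(\frac{f(v)Q}{dHX}\Big)w\Big(\frac{f(v,v')}{pd'X}\Big)\quad\text{if }d'\mid d\text{ and }\det(v,v')=\kappa pd'.
\end{align}
The model has $e^{O(k)}$ vertices. We define $B_p,\Pi_p,C_1$ for it as before, and we denote the matrix \eqref{eq:A} by $A(f,\xi)$.

\begin{lemma}\label{lemma:model}
Let the lines $\xi_\ell$ be independent and uniformly distributed. Then, uniformly in $f$,
\[
\E_\xi\operatorname{tr}A(f,\xi)^k\le e^{O(k)}(k^2\Delta^{3/2})^k.
\]
\end{lemma}

\begin{proof}
Along an edge we have $f(v)f(v')=f(v,v')^2-(pd'X)^2$, and therefore
\begin{align}\label{eq:sizes}
f(v)\asymp-f(v')\asymp pd'X.
\end{align}
We need three facts, which hold for every $\xi$.

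(i) \emph{A centre has $O(\Delta)$ neighbours.} There are $\Delta$ choices for $d'$. The determinant then fixes $v'$ up to multiples of $v$. By \eqref{eq:sizes}, adding $v$ to $v'$ changes the argument of $w$ by $\asymp1$.

(ii) \emph{For each $p$, a leaf has $O(1)$ neighbours with first entry $p$. If one of them is active, then $v'\in\Gamma_p$.} If there is a neighbour, the content of $v'$ divides $\kappa$. Hence $v$ is fixed up to multiples of $v'/2$, and we use \eqref{eq:sizes} again. The vector $v$ determines $d$. The last assertion holds because $v$ is primitive and $p\mid\det(v,v')$.

(iii) \emph{If $p\in\mc P_1$ and $p'\in\mc P_2$, then a centre $(p,v,d)$ has at most one neighbour $(v',d')$ with $v'\in\Gamma_{p'}$.} Choose $v^*\in\Z^2$ with $\det(v,v^*)=1$. Write two such neighbours as $(v_i',d/q_i)$, where $v_i'=j_iv+\kappa p(d/q_i)v^*$ with $j_i\in\Z$. The corresponding arguments of $w$ differ by $(j_1q_1-j_2q_2)f(v)/(pdX)$. This forces $j_1q_1-j_2q_2\ll Q$. On the other hand, $p'$ divides
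\[
q_1q_2\det(v_1',v_2')=\kappa pd\,(j_1q_1-j_2q_2).
\]
As $p'$ is much larger than $Q$, we conclude that $j_1q_1=j_2q_2$, that is, $q_1v_1'=q_2v_2'$. Comparing the odd parts of the contents gives $q_1=q_2$ and $v_1'=v_2'$.

Now we fix all lines except the $\xi_p$ with $p\in\mc P_2$. This determines the vertices, the matrix $C_1$ and all the matrices $B_p$. Put
\[
\Omega=1+\max_{v'}\#\{p\in\mc P_1\mid v'\in\Gamma_p\},
\]
where $v'$ runs over the vectors in $\mc V$ whose content is a power of $2$. The squared norm of a nonnegative matrix is at most its largest row sum times its largest column sum. For $p\in\mc P_2$, we therefore obtain from (i)--(iii) that
\[
\|B_p\|^2\ll\Delta,\qquad\|C_1\|^2\ll\Delta\Omega,\qquad\|\Pi_pB_pC_1^T\|^2\ll\Delta\Omega.
\]
In the last case the row sums are $O(\Delta\Omega)$, while the column sums are $O(1)$ by (ii) and (iii). This is the source of the saving.

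The matrices $A_p=C_1B_p^T\Pi_pB_pC_1^T$ with $p\in\mc P_2$ are independent and positive semidefinite, and $\|A_p\|\ll\Delta\Omega$. A primitive vector lies in $\Gamma_p$ with probability $1/(p+1)$. Hence $A(f,\xi)=\sum_p(A_p-\E A_p)$, and
\[
\Big\|\sum_p\E(A_p-\E A_p)^2\Big\|\le\Big\|\sum_p\E A_p^2\Big\|\ll\Delta\Omega\,\Big\|\sum_p\E A_p\Big\|\ll\Delta^3\Omega^2.
\]

We apply the matrix Bernstein inequality \cite[Theorem 1.4]{Tr}. It states that independent symmetric $m\times m$ matrices $Y_i$ with mean zero, $\|Y_i\|\le\rho_0$ and $\|\sum\E Y_i^2\|\le\sigma^2$ satisfy
\[
\operatorname{Prob}\Big(\Big\|\sum Y_i\Big\|\ge t\Big)\le2m\exp\Big(-\frac{t^2/2}{\sigma^2+\rho_0t/3}\Big).
\]
For $t\ge1$, the probability that $\|A(f,\xi)\|\ge t\Delta^{3/2}\Omega$ is therefore at most $e^{O(k)-ct}$ with a constant $c>0$. Integrating over $t$, we find that the conditional expectation of $\operatorname{tr}A(f,\xi)^k$ is at most $e^{O(k)}(k\Delta^{3/2}\Omega)^k$. Finally,
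\[
\E_\xi\,\Omega^k\le k^k\,\E_\xi\,e^\Omega\ll k^k\,|\mc V|\prod_{p\in\mc P_1}\Big(1+\frac{e-1}{p+1}\Big)\le k^ke^{O(k)}.\qedhere
\]
\end{proof}

We now transfer this bound to the actual graph.

\begin{lemma}\label{lemma:A}
We have $\E\,|\langle A\phi,\phi\rangle|\ll Z\LL^2\Delta^{1/2}$.
\end{lemma}

\begin{proof}
Since $k$ is even, the spectral theorem and Jensen's inequality give
\begin{align}\label{eq:jensen}
|\langle A\phi,\phi\rangle|^k\le\|\phi\|^{2k-2}\langle A^k\phi,\phi\rangle\le\|\phi\|^{2k-2}\sum_{\mathbf c}|(A^k\phi)(\mathbf c)|,
\end{align}
where $\mathbf c=(p_0,\mf M_0,\mf D_0)$ runs over the support of $\phi$ with $p_0\in\mc P_1$. Given $\mathbf c$, write $\mf M_0\mf D_0=\mf b_f^{-1}$ with $f=[a,b,c]$ and $0\le b<2a$. Then $X\le a\le e^kX$, and each $f$ arises from at most $e^k$ centres.

Consider the model for $f$ and $\xi(f)=(\xi_\ell(f))_\ell$, at first without the restriction to $\mc V$. We discard the centres with $f(v)<0$ and the leaves with $f(v')>0$, which are isolated. The other vertices are mapped to the actual graph by
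\[
(p,v,|\mf D|)\mapsto(p,\langle v\rangle/\mf D,\mf D),\qquad(v',|\mf E|)\mapsto(\langle v'\rangle/\mf E,\mf E).
\]
This map preserves activity and sends $(p_0,(1,0),|\mf D_0|)$ to $\mathbf c$. By \eqref{eq:product}, an edge \eqref{eq:modeledge} is sent to an edge \eqref{eq:edge} of the same weight, with
\[
a\bar vv'=|\mf E|(y+p\sqrt n).
\]
Conversely, given an edge \eqref{eq:edge} and a preimage of one of its ends, this equation determines a preimage of the other end uniquely. Hence walks starting at $\mathbf c$ lift uniquely to the model.

Along an edge we have $v'/v=(y+p\sqrt n)/|\mf q\mf M|$, and both conjugates of this number are $\asymp1$ in absolute value. By \eqref{eq:coordinates}, the lifts of walks of length $4k$ therefore stay in $\mc V$ if $c_0$ is large enough. As $|\phi|\le1$, it follows that
\[
|(A^k\phi)(\mathbf c)|\le e^{O(k)}\|A(f,\xi(f))\|^k\le e^{O(k)}\operatorname{tr}A(f,\xi(f))^k.
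\]
Let $\Phi_0$ be a tame function with values in $[0,1]$ that equals $1$ on $[1,e^k]\times[0,2e^k]$ and is supported in $[\frac12,3e^k]\times[-1,3e^k]$. The traces are nonnegative, so
\begin{align}\label{eq:traces}
\E\sum_{\mathbf c}|(A^k\phi)(\mathbf c)|\le e^{O(k)}\,\E\sum_f\Phi_0\Big(\frac aX,\frac bX\Big)\operatorname{tr}A(f,\xi(f))^k.
\end{align}

We expand the trace as a sum over the $e^{O(k^2)}$ sequences of $4k$ possible vertices. Each term is a product of three factors:
\begin{itemize}
\item a product of weights \eqref{eq:modeledge}, which is a tame function of $(a/X,b/X)$ after multiplication by $\Phi_0$;
\item a function, bounded by $1$, of the lines at the $O(kJ)$ primes that occur in the labels $p,d,d'$ of the sequence;
\item the product of the indicators of $\xi_\ell\notin\mc X_\ell$ over the other primes $\ell\sim P$, where $\mc X_\ell$ is the set of lines spanned by the vectors of the $2k$ centres.
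\end{itemize}
By the Bonferroni inequalities, the third factor equals
\[
\sum_{|I|<k^3}(-1)^{|I|}\prod_{\ell\in I}1_{\xi_\ell\in\mc X_\ell}+O\Big(\sum_{|I|=k^3}\prod_{\ell\in I}1_{\xi_\ell\in\mc X_\ell}\Big),
\]
where $I$ runs over sets of such primes. For independent uniform lines, the error term has mean $\ll(2k)^{k^3}/(k^3)!\le e^{-k^3}$.

After this expansion there are at most $T$ terms in all, and each depends on the lines at a set of primes with product at most $T$. We apply Lemma \ref{lemma:equi} to all of them, including those in the error term. The expectation on the right of \eqref{eq:traces} becomes
\[
\frac{L(1,\chi_D)X}{2\zeta(2)}\iint\Phi_0(y_1,y_2)\,\E_\xi\operatorname{tr}A(f_{y_1,y_2},\xi)^k\,\frac{dy_1dy_2}{y_1}+O(X),
\]
where $f_{y_1,y_2}=[y_1X,y_2X,*]$ has discriminant $D$. By Lemma \ref{lemma:model}, this is at most $Xe^{O(k)}(k^2\Delta^{3/2})^k$. We insert this bound in \eqref{eq:jensen} and use \eqref{eq:phi} and $X\le Z\LL/\Delta$. H\"older's inequality then gives $\E|\langle A\phi,\phi\rangle|\ll k^2\Delta^{3/2}\cdot Z\LL/\Delta$.
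\end{proof}

\section{Estimates for the averaged term}

It remains to bound $\Sigma$. For $\lambda=y+t\sqrt n\in K$, put $W(\lambda)=V(t/H)w(y/(tX))$. This is a fixed smooth function of $(\lambda,\bar\lambda)/(HX)$, supported where $\lambda\asymp-\bar\lambda\asymp HX$. For $j\in\Z$ and $\mf q,\mf q'\in\mc D_r$ we define
\[
\mc C_j(\mf q,\mf q')=\sum_{\mf M}V\Big(\frac{|\mf M|Q}{HX}\Big)^2\sum_{\lambda\in\overline{\mf M}}W(\lambda)W(\lambda+j|\mf M|)\,u_1\Big(\frac{(\lambda)}{\bar{\mf q}\overline{\mf M}}\Big)u_1\Big(\frac{(\lambda+j|\mf M|)}{\bar{\mf q}'\overline{\mf M}}\Big),
\]
where $\mf M$ runs over all integral ideals. This sum vanishes unless $j\ll Q$. Throughout this section the marks are fixed, and hence so is $u$. Expectations refer to the remaining random choices.

\begin{lemma}\label{lemma:C}
For $j\ne0$ we have $\E\,|\mc C_j(\mf q,\mf q')|\ll H^2XQ^{O(1)}/z$.
\end{lemma}

\begin{proof}
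Put $\mf A=(\lambda)/\overline{\mf M}$, so that $|\mf M|=-\lambda\bar\lambda/|\mf A|$. Then $\lambda+j|\mf M|=\eta\lambda$ with $\eta=1-j\bar\lambda/|\mf A|$. For a fixed integral ideal $\mf A$, the number $\lambda$ runs over $\mf A$, and so $\eta$ runs over $1+j\mf A^{-1}$. The weights force $\eta$ to be totally positive. Hence
\[
\mc C_j(\mf q,\mf q')=\sum_{\mf A}\sum_{\substack{\eta\in1+j\mf A^{-1}\\ \eta,\bar\eta>0}}u_1(\mf A/\bar{\mf q})\,u_1(\eta\mf A/\bar{\mf q}')\,\Phi\Big(\frac{|\mf A|}{QHX},\frac{|\eta\mf A|}{QHX},\frac\eta{\bar\eta}\Big).
\]
Here $\Phi$ is supported in a fixed compact subset of $(0,\infty)^3$. Its derivatives of order $i$ are $\ll_iQ^i$, because $\bar\lambda=(1-\eta)|\mf A|/j$.

We sort the terms by $\mf d=(\mf A,j)$ and write $(j)=\mf d\mf k$ and $\mf A=\mf d\mf a$, so that $(\mf a,\mf k)=1$. The condition on $\eta$ then says exactly that $\eta\in K_{\mf k}$ and that $\mf a'=\eta\mf a$ is integral.

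Let $I_{\mf k}$ be the group of fractional ideals coprime to $\mf k$. The map $\eta\mapsto((\eta),\log(\eta/\bar\eta))$ embeds $K_{\mf k}$ as a lattice in $I_{\mf k}\times\R$. By the class number formula, its covolume $v_{\mf k}$ satisfies $v_{\mf k}\gg XL(1,\chi_D)\gg X/\LL$. Poisson summation on this group reads
\begin{align}\label{eq:poisson}
\sum_{\eta\in K_{\mf k},\ \mf a'=\eta\mf a}\varphi\Big(\log\frac\eta{\bar\eta}\Big)=\frac1{v_{\mf k}}\sum_{\psi\md{\mf k}}\hat\varphi(\tau_\psi)\psi(\mf a')\overline{\psi(\mf a)},
\end{align}
where $\hat\varphi(\tau)=\int\varphi(y)e^{-i\tau y}dy$.

We apply Mellin inversion in the first two variables of $\Phi$ and \eqref{eq:poisson} in the third. No $\mf p$ divides $j\bar{\mf q}\bar{\mf q}'$, so the resulting sums over $\mf a$ and $\mf a'$ factor. Indeed,
\[
\sum_{\mf a}u_1(\mf d\mf a/\bar{\mf q})\psi(\mf a)|\mf a|^{it}=\Theta(\psi,t)\,U(\psi,t)
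\]
with
\[
\Theta(\psi,t)=\sum_{p\in\mc P_1}\psi(\mf p)p^{it},\qquad U(\psi,t)=\sum_{\mf a}u(\mf d\mf a/\bar{\mf q})\psi(\mf a)|\mf a|^{it}.
\]
We integrate by parts twenty times in each variable and use $2|y_1y_2|\le|y_1|^2+|y_2|^2$. It then suffices to show, for all $\mf d,\mf q,t$, that
\begin{align}\label{eq:goal}
\frac1{v_{\mf k}}\sum_{\psi\md{\mf k}}\frac{\E|\Theta(\psi,t)|^2\,|U(\psi,t)|^2}{(1+|\tau_\psi|)^{20}}\ll(1+|t|)^8\,\frac{H^2XQ^{O(1)}}z.
\end{align}

Consider first the nondegenerate characters. The sum $\Theta$ has independent bounded terms, and its mean is a quarter of the sum in Lemma \ref{lemma:primes}(b). Using the trivial bound if $|t|$ or $|\tau_\psi|$ exceeds $z$, we obtain
\[
\E|\Theta(\psi,t)|^2\ll(1+|t|+|\tau_\psi|)H^2/z.
\]
Choose a continuous $\varphi$ of compact support with
\[
\hat\varphi(\tau)=\frac{\sin^2\tau}{\tau^2}+\frac{\sin^2(\tau-1)}{(\tau-1)^2}\asymp\frac1{1+\tau^2}.
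\]
Reading \eqref{eq:poisson} backwards gives
\[
\frac1{v_{\mf k}}\sum_\psi\frac{|U(\psi,t)|^2}{1+\tau_\psi^2}\ll\sum_{\mf c}\sum_{|\eta|,|\bar\eta|\ll1}|u(\mf c)u(\eta\mf c)|\ll X\LL.
\]
In the last step we used \eqref{eq:sup} and the fact that $\eta\in\mf c^{-1}$. Since $\mf c$ has norm $\asymp X$ and content at most $2$, there are $O(1)$ such $\eta$ by \eqref{eq:coordinates}. The nondegenerate characters thus satisfy \eqref{eq:goal}.

Now let $\psi$ be degenerate. We insert the definition of $u$ into $U(\psi,t)$ and call its summation variables $x,\mf q'',\mf m$. Then
\[
\mf a\bar{\mf m}=(x+\sqrt n)\mf e^{-1},\qquad\mf e=\mf d\bar{\mf q}''/\bar{\mf q}.
\]
The norm of $\mf m$ lies in $\mc H$ and has no prime factor below $z/2$, so $\psi(\bar{\mf m})=1$ by \eqref{eq:degenerate}. Fix $\mf q''$ and put $R=|j|\,|\mf q''|\ll Q^2$. Since $R\in\mf e\mf k\cap\bar{\mf q}''$, the class of $x$ modulo $R$ decides whether $\bar{\mf q}''\mid x+\sqrt n$, and whether $(x+\sqrt n)\mf e^{-1}$ is integral and coprime to $\mf k$. In that case it also determines the value of $\psi$ on this ideal, because $\tau_\psi=0$. Therefore
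\[
U(\psi,t)\ll Q^{3}\max_{R\ll Q^2}\max_{x_0}\Big|\sum_{g,m}\alpha(m)\sum_{\substack{x\equiv x_0\md R\\ gm\mid n-x^2}}w\Big(\frac xX\Big)\Big(\frac{n-x^2}{gm}\Big)^{it}\Big|.
\]
We apply Lemma \ref{lemma:roots} with $G=z/2$. The main term contains the factor $\sum_m\alpha(m)\rho(m)m^{-1-it}$, which is $\ll(1+|t|)z^{-1/2}$ by \eqref{eq:meanzero}. Hence
\[
U(\psi,t)\ll Q^{O(1)}(1+|t|)^4Xz^{-1/2}.
\]
There are $O(1)$ degenerate characters, and we have $|\Theta|\le H$ and $v_{\mf k}\gg X/\LL$. This proves \eqref{eq:goal}.
\end{proof}

\begin{lemma}\label{lemma:Sigma}
We have $\E\,\Sigma\ll Z\LL^3$.
\end{lemma}

\begin{proof}
For $p\in\mc P_2$, we extend $B_p$ by the formula \eqref{eq:edge} to all pairs $(\mf N,\mf E)$ for which $\mf N$ is not divisible by the rational prime $p$. If such a pair has a neighbour, then $\mf N$ has norm $\asymp HX$ and content at most $2$. This leaves $O(1)$ values of $y$, and each of them determines the centre. Likewise, a centre has $O(1)$ neighbours for each $\mf q\mid\mf D$. Hence the extended matrix satisfies $\|B_p\|^2\ll\Delta$.

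We regard $u_1$ as a function of $(\mf N,\mf E)$. It is supported on the pairs just described, so Lemma \ref{lemma:lift} gives
\[
\Sigma\ll\frac1H\sum_{p\in\mc P_2}\|B_pu_1\|^2+Z.
\]
The value of $B_pu_1$ at a centre is
\[
V\Big(\frac{|\mf M|Q}{HX}\Big)\sum_{\mf q\mid\mf D}\sum_\lambda W(\lambda)\,u_1\Big(\frac{(\lambda)}{\bar{\mf q}\overline{\mf M}}\Big).
\]
Here $\mf q\in\mc D_r$, and $\lambda=y+p\sqrt n$ runs over one coset of $|\mf M|\Z$ in $\overline{\mf M}$, since $\mf M$ is primitive. Different $p$ give different cosets. By positivity we may sum the squares over all $\mf M$, all $\mf D\in\mc D_J$ and all cosets. This yields
\[
\sum_{p\in\mc P_2}\|B_pu_1\|^2\le\sum_{\mf D\in\mc D_J}\sum_{\mf q,\mf q'\mid\mf D}\sum_{j\ll Q}\mc C_j(\mf q,\mf q').
\]
By Lemma \ref{lemma:C} and \eqref{eq:marks}, the terms with $j\ne0$ have expectation $O(HZ)$.

Let $j=0$, and fix $\mf q$ and $\mf M$. If $\mf q\mf M$ has content $h$, then an element $\lambda=y+t\sqrt n$ of $\bar{\mf q}\overline{\mf M}$ with $W(\lambda)\ne0$ allows $O(H/h)$ values of $t$, and $O(h)$ values of $y$ for each of them. So there are $O(H^2X\LL/Q)$ pairs $(\mf M,\lambda)$ for each $\mf q$.

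For such a pair, an ideal $\mf q'\ne\mf q$ contributes only if some mark dividing $\mf D/\mf q$ divides $\bar\lambda$. This happens for a proportion $\ll\LL^3/P\ll1/\Delta$ of the $\mf D$ divisible by $\mf q$. By \eqref{eq:sup} and \eqref{eq:marks}, the terms with $j=0$ therefore contribute
\[
\ll|\mc D_J|\,\Delta\cdot\frac{H^2X\LL}Q\cdot\LL^2\ll HZ\LL^3.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bilinear}]
By \eqref{eq:split} and Lemmas \ref{lemma:A} and \ref{lemma:Sigma}, we have $\E|\langle\tilde u_1,\tilde u_2\rangle|\ll Z\LL^2\Delta^{-1/4}$. Together with \eqref{eq:cs} and \eqref{eq:lifted}, this gives $S(\alpha,\beta)^2\ll X^2\LL^3\Delta^{-1/4}$. The theorem follows since $\Delta\asymp\LL^{r/100}$.
\end{proof}

\section{Applications}

Theorem \ref{thm:bilinear} allows us to replace an arbitrary subset of $\mc U$ by $\mc U$ itself, which a sieve can handle. For a set $\mc A$ we write $\rho(\mc A)=\sum_{m\in\mc A}\rho(m)$.

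\begin{lemma}\label{lemma:count}
Let $n$ be regular, and let $\nu\ge1$ and $r\ge800(2\nu+5)$. Let $m_0\ll1$ be a positive integer whose prime factors divide $R_0$, and suppose that $h=(n-x_0^2)/m_0$ is an integer coprime to $R_0$ for some $x_0\in\Z$. Put $Y=4X/(3m_0H)$. Let $\mc A\subseteq\mc U$, and let $\mc B$ be a set of integers $l\sim Y$ that lie in $h\mc H$ and have no prime factor $\le z$. If $\rho(\mc A)\gg M\LL^{-\nu}$ and $\rho(\mc B)\gg Y\LL^{-\nu}$, then
\[
n=x^2+m_0\,qgp\,ml,\qquad m\in\mc A,\quad l\in\mc B,
\]
has $\gg X\LL^{-2\nu-2}$ solutions, with $q,g,p$ as in the definition of $S(\alpha,\beta)$.
\end{lemma}

\begin{proof}
Split the range $m\sim M$ into $\lfloor z\rfloor$ intervals $I$ of equal length. Put $\delta_I=\rho(\mc A\cap I)/\rho(\mc U\cap I)$, with $\delta_I=0$ if the denominator vanishes. Since $\rho(\mc U\cap I)\ll M\LL/z$, we have $\sum_I\delta_I\gg z\LL^{-\nu-1}$, and
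\[
\alpha=1_{\mc A}-\sum_I\delta_I1_{\mc U\cap I}
\]
satisfies \eqref{eq:meanzero}. Let $\beta$ be the indicator of $m_0\mc B$. Theorem \ref{thm:bilinear} gives
\begin{align}\label{eq:compare}
S(1_{\mc A},\beta)=\sum_I\delta_I\,S(1_{\mc U\cap I},\beta)+O(X\LL^{-2\nu-3}).
\end{align}

Fix $I,q,g$. Let $0\le V_I\le1_I$ be a smooth function that equals $1$ on the middle half of $I$ and has $i$-th derivative $\ll(z/M)^i$. We sieve the integers
\[
m=\frac{n-x^2}{m_0qgpl},\qquad x\equiv x_0\md{m_0R_0},\quad l\in\mc B,
\]
with the weights $w(x/X)V_I(m)$. They automatically lie in $\mc H$.

Let $d\le z^{O(1)}$ be a squarefree product of primes $\le z$ that do not divide $R_0$. The condition $dqg\mid n-x^2$ confines $x$ to $\rho(dqg)$ classes modulo $R=m_0R_0dqg$, and $R$ is coprime to $pl$. We apply Mellin inversion to $V_I$ and use Lemma \ref{lemma:roots} with $G=H$. This shows that the $m$ divisible by $d$ have total weight
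\[
\frac{\rho(dqg)}{m_0R_0dqg}\sum_{p,l}\frac{\rho(pl)}{pl}\int w\Big(\frac xX\Big)V_I\Big(\frac{n-x^2}{m_0qgpl}\Big)dx+O\big(XH^{-1/2}z^{O(1)}\big).
\]
By the choice of $Y$, we have $\frac23n<m_0qgpml<\frac7{10}n$ for $m\in I$. Each integral is therefore $\gg X/z$.

The density $\rho(dqg)/(d\rho(qg))$ is multiplicative in $d$ and at most $2/\ell$ at each sifting prime $\ell\ge3$. By the fundamental lemma of sieve theory \cite[Chapter 6]{IK}, the $m$ without prime factors $\le z$ have total weight
\[
\gg\frac{X\LL^{-\nu}}{qgz(\log z)^2}\sum_p\frac1p.
\]
We sum over $q$ and $g$ using Lemma \ref{lemma:primes}(a), and obtain $S(1_{\mc U\cap I},\beta)\gg X\LL^{-\nu-1}/z$. The claim follows from \eqref{eq:compare}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $E$ be the Galois closure over $\Q$ of the narrow Hilbert class field of $F$. Then every prime in $\mc S$ is the norm of a totally positive element of $\mc O_F$. Let $\mc E_F$ be the set of irregular squarefree integers. It satisfies \eqref{eq:exc} by Lemma \ref{lemma:regular}, and by definition it is finite under the stated hypothesis.

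Let $n$ be regular and locally represented. For each prime $\ell\mid R_0$, choose a local solution $(x_\ell,y_\ell)$. If $\ell^3\mid N_F(y_\ell)$, then $n$ is the square of a unit of $\Z_\ell$, because $n$ is squarefree. In this case $n-N_F(\ell^3)$ is a square as well, and we take $y_\ell=\ell^3$ instead. Thus
\[
m_0=\prod_{\ell\mid R_0}\ell^{v_\ell(N_F(y_\ell))}\ll1.
\]
Choose $x_0\in\Z$ and a totally positive $y_0\in\mc O_F$ that are congruent to these local solutions modulo $m_0R_0$. Then $h=(n-x_0^2)/m_0$ is an integer coprime to $R_0$. Moreover, $y_0\mc O_F=\mf s\mf t$, where $\mf s$ has norm $m_0$ and the norm of $\mf t$ is congruent to $h$ modulo $R_0$.

Call a prime $p_1$ \emph{suitable} if it splits in $K$ and is the norm of a prime ideal in the narrow ray class of $\mf t$ modulo $R_0$. Then $p_1\equiv h\md{R_0}$, and $m_0p_1$ is the norm of an element of $\mc O_F$.

Put $\nu=\lceil1/\eps\rceil$ and $r=800(2\nu+5)$. Let $\mc A$ consist of the products of $\nu$ primes $p_i\in\mc S$ with $p_i^\nu\sim M$. Let $\mc B$ consist of the products $p_1\cdots p_\nu$ with $p_i^\nu\sim Y$, where $p_1$ is suitable and the other factors lie in $\mc S$. By Lemma \ref{lemma:primes}(a), these sets satisfy the assumptions of Lemma \ref{lemma:count}.

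In each of the resulting solutions, $n-x^2$ is $m_0p_1$ times a product of primes from $\mc S$. It is therefore a positive norm from $\mc O_F$, and its prime factors are at most $n^\eps$. Since $n-x^2$ has $O(1)$ prime factors, each $x$ occurs in $O(1)$ solutions. The theorem follows with $C=2\nu+2$.
\end{proof}

For $F=\Q$ every $n$ is locally represented. For $F=\Q(i)$, a squarefree $n$ is locally represented exactly if $n\not\equiv7\md8$. This gives Corollary \ref{cor:smooth}.

For Corollary \ref{cor:primes}, we apply Lemma \ref{lemma:count} with $E=\Q$, $m_0=\nu=1$, $r=j-4$ and $x_0\equiv n+1\md2$. We let $\mc A$ and $\mc B$ be the sets of primes in $\mc S$ of size $\sim M$ and $\sim Y$, respectively. Then $n-x^2=qgp\cdot ml$ is a product of exactly $j$ primes, and $qgp\le H^2$. Lemma \ref{lemma:regular} bounds the number of exceptions.

\end{document}
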